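\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\jx}{\langle x\rangle}
\numberwithin{equation}{section}

\title[Soliton resolution in two dimensions]{Soliton resolution for the wave equation with a potential in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71; 35B40, 35B41, 35B60}
\keywords{wave equation, dimension two, soliton resolution, steady states, Morawetz estimates, Carleman estimates}

\begin{document}
\begin{abstract}
We describe the long-time behavior of large solutions of $u_{tt}-\Delta u+Vu+|u|^{p-1}u=0$ in the plane, for $5\le p\le 9$ and an arbitrary bounded potential $V=O(|x|^{-3})$. Every solution of finite energy converges, in the local energy norm, to the set of steady states. If the data have compact support, the solution is asymptotically a steady state plus a free wave in the global energy norm. No symmetry, smallness or spectral condition is imposed.
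\end{abstract}
\maketitle

\section{Introduction}
\subsection{Results}
This paper concerns large solutions of the defocusing wave equation
\begin{equation}\label{eq}
u_{tt}-\Delta u+Vu+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Both $u$ and $V$ are real, and $V$ is any measurable function with
\begin{equation}\label{V}
|V(x)|\le C\jx^{-3}.
\end{equation}
The conserved energy is
\[
\int_{\R^2}\frac12u_t^2+\frac12|\nabla u|^2+\frac12Vu^2+\frac{|u|^{p+1}}{p+1}\,dx .
\]
Let $\X=\{u\in L^{p+1}:\nabla u\in L^2\}$. Since $\X\subset L^{2p}$, a contraction argument and the conservation of energy show that all data in $\X\times L^2$ produce a unique global solution, which stays bounded in $\X\times L^2$. We call these the finite energy solutions. The set of steady states is
\[
\Sigma=\{Q\in\X:-\Delta Q+VQ+|Q|^{p-1}Q=0\}.
\]

Beceanu \cite{Bec} proved reversed Strichartz and decay estimates for the linear part of \eqref{eq}. He deduced that small solutions disperse if $p\geq7$ and $H=-\Delta+V$ has neither eigenvalues nor a resonance at zero. In the plane this spectral condition fails whenever $\int V<0$. Once $H$ has a negative eigenvalue, the energy has a nonzero minimizer, and not every solution disperses. Our main result is that steady states are the only obstruction, for data of any size.

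\begin{theorem}\label{main}
Let $5\le p\le9$, assume \eqref{V}, and let $u$ be a finite energy solution of \eqref{eq}.

\textup{(i)} Every sequence $t_n\to\infty$ has a subsequence along which
\[
(u(t_n),u_t(t_n))\to(Q,0)\quad\text{in }H^1_{loc}\times L^2_{loc}
\]
for some $Q\in\Sigma$. These limits form a compact connected set.

\textup{(ii)} If the initial data have compact support, there is a finite energy solution $u_L$ of the free wave equation such that
\[
\lim_{t\to\infty}\ \inf_{Q\in\Sigma}\big\|\nabla_{t,x}\big(u(t)-Q-u_L(t)\big)\big\|_{L^2(\R^2)}=0 .
\]
\end{theorem}

The theorem covers the quintic, septic and nonic equations. If $\Sigma$ is finite or countable, connectedness implies that $u$ selects a single steady state. Here is one such case.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, suppose that $H$ has at most one negative eigenvalue, counted with multiplicity. Then $\Sigma$ consists of $0$ and at most one pair $\pm Q$, and every finite energy solution converges locally to one of these. If $H\geq0$, the limit is $0$, and solutions with compactly supported data scatter.
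\end{corollary}
\begin{proof}
The form $\mathfrak h(\phi)=\int|\nabla\phi|^2+V\phi^2$ is continuous on $\X$, in which $C_c^\infty$ is dense. If $Q\in\Sigma$, its positive and negative parts are $\mathfrak h$-orthogonal, and $\mathfrak h(Q_\pm)=-\int Q_\pm^{p+1}$. Hence $Q=0$ if $H\ge0$, and $Q$ cannot change sign if $H$ has only one negative eigenvalue.

For uniqueness we argue as in \cite{BO}. Let $Q_1,Q_2\in\Sigma$ be positive. Testing the equation of $Q_1$ with $\phi^2/Q_1$ gives $\mathfrak h(\phi)+\int Q_1^{p-1}\phi^2\geq0$. Take $\phi=Q_2$, exchange the indices, and add. This gives $\int(Q_1^{p-1}-Q_2^{p-1})(Q_1^2-Q_2^2)\le0$, so $Q_1=Q_2$.
\end{proof}

\begin{remark}
The range of $p$ comes from the explicit inequalities in the appendices. We do not expect it to be optimal, but we have no proof for large $p$. We also do not prove (ii) for general data of finite energy, nor convergence to a single state when $\Sigma$ contains a continuum.
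\end{remark}

To prove (i) we show that every limit $U$ of time translates of $u$ is stationary. The difference $U(t+\tau)-U(t)$ solves a linear equation with a time-dependent potential, to which we apply the following rigidity theorem. The seminorms $E_R$ and $L_R$, defined in \eqref{norms}, measure $\nabla_{t,x}w$ and $w/R$ in $L^2(|x|\sim R)$, uniformly in time.

\begin{theorem}\label{rigid}
Let $q=q_0(|x|)+q_1(t,x)$ be bounded on $\R\times\R^2$. Assume that $r^2q_0(r)$ has a finite nonnegative limit as $r\to\infty$ and that $|q_1|\les\jx^{-2-\epsilon}$ for some $\epsilon>0$. Let $w_{tt}-\Delta w+qw=0$ on $\R\times\R^2$. If $w=\partial_tW$ and
\[
E_R(w)+L_R(w)\les R^{-b_0},\qquad L_R(W)\les R^{C}
\]
for some $b_0,C>0$, then $w=0$.
\end{theorem}

The main difficulty is to reach the hypotheses of Theorem \ref{rigid}, and it is specific to the plane. Put $\alpha=2/(p-1)$. Steady states can decay as slowly as $\alpha^\alpha|x|^{-\alpha}$, which is an exact solution when $V=0$. Correspondingly, the Morawetz estimate only gives $|U|\les|x|^{-\alpha}$. The potential $p|U|^{p-1}$ then has exactly inverse-square size, with no smallness. A priori it may vary in time at every scale, and the tail of $U$ might absorb the radiation emitted by its core.

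We rule this out with a new monotonicity formula, Lemma \ref{calib}. In it the energy density is replaced by a nonnegative density that vanishes on a one-parameter family of radial stationary tails. The multiplier is a vector field adapted to the light cone.

\subsection{History of the problem}
For $V=0$, large solutions in the plane were studied by Glassey and Pecher \cite{GP}, Wei and Yang \cite{WY}, and Li, Shen and Wei \cite{LSW1}. In that case there are no nonzero steady states, and the classical multiplier identities give decay. A trapping potential destroys their sign. The linear theory of \cite{Bec} applies to general potentials, but it gives perturbative nonlinear results.

Komech conjectured that solutions of generic autonomous Hamiltonian wave equations without symmetries are attracted to stationary states. This is known for localized nonlinearities in one dimension and for several models with a finite-dimensional interaction; see \cite{Kom}. For the focusing energy-critical equation, soliton resolution was proved in \cite{DKM} for radial solutions in dimension three, and in \cite{DJKM} along a sequence of times without symmetry. A recent counterexample \cite{CHS} for that equation shows that the limiting profile may keep changing. This is one reason to state Theorem \ref{main} as convergence to a set. Mavrogiannis, Soffer and Wu \cite{MSW} split solutions of a class of wave equations into a free wave and a localized part, without showing that the latter is stationary.

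The closest earlier work is that of Jia, Liu and Xu \cite{JLX}. They proved the analogue of Theorem \ref{main} for \emph{radial} solutions of the quintic equation in dimension three, using channels of energy. Jia, Liu, Schlag and Xu \cite{JLSX} then used reversed Strichartz estimates to construct global center-stable manifolds without symmetry. They left the behavior of general nonradial solutions open and pointed to the lack of an effective monotonicity formula. We know of no earlier result like Theorem \ref{main} in the plane, even for radial solutions.

Several ingredients below are borrowed. Proving that limit solutions are stationary because they do not radiate is the strategy of \cite{Kom,DKM}. Lemma \ref{mor} is a variant of the estimates of Morawetz \cite{Mor} and Nakanishi \cite{Nak}. The Carleman estimate in Section \ref{s:rigid} is of the kind used to exclude positive eigenvalues \cite{FH} and to prove local energy decay \cite{MST}; for unique continuation of waves from infinity see \cite{ASS,AS}. Completing a square along a field of extremals is a classical device of Weierstrass. The use of the scaling identity in Section \ref{s:rad} follows \cite{BS}.

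\section{Preliminaries}
\subsection{Notations}
We write $A\les B$ for $A\le CB$; constants may depend on $p$, $V$ and the solution. Let $\jx=(1+|x|^2)^{1/2}$, $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. In polar coordinates $(r,\theta)$, put $\partial_\pm=\partial_t\pm\partial_r$. A bar denotes the mean in $\theta$, and $\tilde\phi=\phi-\bar\phi$. Set
\[
f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad e(u)=\frac12|\partial u|^2+F(u),
\]
\[
\alpha=\frac2{p-1}\in\Big[\frac14,\frac12\Big],\qquad m_*=\alpha^\alpha,\qquad \nu=\alpha\sqrt p\in\Big[\frac34,\frac{\sqrt5}2\Big].
\]
Thus $m_*^{p-1}=\alpha^2$ and $f'(m_*)=\nu^2$. We fix a smooth radial $\chi$, $0\le\chi\le1$, equal to $1$ for $|x|\le1/4$ and to $0$ for $|x|\geq1/2$.

Let $\A_1=\{|x|<2\}$, and $\A_R=\{R/2<|x|<2R\}$ for dyadic $R\geq2$. For functions defined for all $t\in\R$, put
\begin{equation}\label{norms}
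\begin{gathered}
E_R(w)=\sup_t\|\partial w(t)\|_{L^2(\A_R)},\qquad L_R(w)=\sup_tR^{-1}\|w(t)\|_{L^2(\A_R)},\\
Y_R(G)=\sup_tR\|G(t)\|_{L^2(\A_R)}.
\end{gathered}
\end{equation}
By the trace inequality, $\ov{w^2}\les(E_R(w)+L_R(w))^2$ on $\A_R$ for $R\geq2$.

Given $0<b_0\le b$ and $K\geq1$, we use the truncated weights
\[
\omega_K(R)=R^{b_0}\min(R,K)^{b-b_0},\qquad \|E(w)\|_K=\sup_R\omega_K(R)E_R(w),
\]
and likewise for $L$ and $Y$. Finally, $P_\lambda$, for $\lambda\in2^{\mathbb Z}$, are smooth Littlewood--Paley projections in the variable $t$.

All solutions belong to $C_tH^1_{loc}\cap C^1_tL^2_{loc}$ and have $\Box u\in L^\infty_{loc}L^2_{loc}$. The multiplier identities are justified by mollification and truncation.

\subsection{Basic properties}
Let $\Box u+\iota f(u)=G$, with $\iota\in\{0,1\}$. For radial functions $h(t,r)$ and $k(t,r)$, put $D=h_r+h/r$ and $M=-\int u_t(hu_r+ku)\,dx$. Integration by parts gives
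\begin{equation}\label{id}
\begin{aligned}
M'=\int&\Big(\frac D2-k\Big)(u_t^2-|\nabla u|^2)+h_ru_r^2+\frac h{r^3}u_\theta^2+\iota\Big(k-\frac D{p+1}\Big)|u|^{p+1}\\
&-\frac12(\Delta k)u^2-u_t(h_tu_r+k_tu)-G(hu_r+ku)\,dx.
\end{aligned}
\end{equation}

\begin{lemma}\label{mor}
For each integer $j\geq4$ there is $c_j\in(0,1)$ with the following property. Let $\varrho(t)\geq2$ be Lipschitz with $|\varrho'|\le c_j$, and put $\sigma=\min(1,\jx/\varrho)^{j+1}$. Suppose that $\partial u$, $u/\jx$ and $G$ lie in $L^\infty_{loc}L^2$, and that $u\in L^\infty_{loc}\X$ if $\iota=1$. Then $h$ and $k$ can be chosen so that $|M|\les\int\sigma|u_t|(|\nabla u|+|u|/\jx)$ and
\[
M'\geq c\int\frac\sigma\jx\Big(1_{\jx\le\varrho}|\partial u|^2+\iota F(u)\Big)-C\int\sigma\Big(\frac{u^2}{\jx^3}+|G||\nabla u|+\frac{|Gu|}\jx\Big).
\]
\end{lemma}
\begin{proof}
Take a smooth nondecreasing $\Theta(s)$ that equals $s^{j+1}$ on $[0,1]$ and is constant for $s\geq2$. With $s=\jx/\varrho$, set
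\[
h=\frac r\jx\Theta(s),\qquad\text{so that}\qquad h_r=\frac{\Theta}{\jx^3}+\frac{r^2}{\jx^2}\frac{\Theta'}\varrho .
\]
Then $\Theta'/\varrho\les h_r\les h/r\sim\sigma/\jx$. In particular, $h_r\gtrsim\sigma/\jx$ where $\jx\le\varrho$.

Fix $0<\delta\le1/4$ with $2\delta h_r\le h/r$, and let $k=D/2-\delta h_r$. The first three terms in \eqref{id} add up to at least $\delta h_r|\partial u|^2$, and $k-D/(p+1)\geq D/12$. The function $k$ is smooth in $x$, with $|k|\les\sigma/\jx$ and $|\Delta k|\les\sigma/\jx^3$.

Next, $|h_t|\les|\varrho'|h_r$, so the term with $h_t$ is absorbed if $c_j$ is small. Finally, $|k_t|\les\varrho^{-2}(\Theta'+s|\Theta''|)$. For $s\geq1$ we have $(\Theta'')^2\les\Theta'$, because $\Theta'\geq0$ is smooth. Therefore $k_t^2\les h_r\sigma/\jx^3$ everywhere, and Cauchy--Schwarz handles the term with $k_t$.
\end{proof}

\begin{lemma}\label{weighted}
Let $0<b_0\le b$. If $\Box w=G$ on $\R\times\R^2$ and $E_R(w)+L_R(w)\les R^{-b_0}$, then
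\[
\|E(w)\|_K\le C(b_0,b)\big(\|L(w)\|_K+\|Y(G)\|_K\big)\quad\text{for all }K\ge1 .
\]
\end{lemma}
\begin{proof}
We may assume that $\|Y(G)\|_K<\infty$. Apply Lemma \ref{mor} with $\iota=0$, $j>2b$ and $\varrho=8R_0+c_j|t-t_0|$. By the decay assumption, $M(t)\to0$ as $t\to\pm\infty$. Also,
\[
\int_\R\min(1,R/\varrho)^{j+1}dt\les R\min(1,R/R_0)^j .
\]
Integrating in time, we bound the average over $|t-t_0|\le R_0/4$ of the energy in the $R_0/4$-neighborhood of $\A_{R_0}$. The local energy inequality then yields
\[
E_{R_0}^2\les\sum_R\min(1,R/R_0)^j(E_R+L_R)(L_R+Y_R)+\sum_{R\sim R_0}Y_R^2 .
\]
Uniformly in $K$, we have $\sum_R\min(1,R/R_0)^j\omega_K(R)^{-2}\les\omega_K(R_0)^{-2}$. Hence
\[
\|E\|_K^2\les(\|E\|_K+\|L\|_K)(\|L\|_K+\|Y\|_K)+\|Y\|_K^2 .
\]
Since $\|E\|_K$ is finite, the lemma follows.
\end{proof}

The next lemma says that a nonradiating angular mode is determined, at each nonzero frequency, by the source at larger radii.

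\begin{lemma}\label{oned}
Let $\psi_{tt}-\psi_{rr}+\varkappa(r)r^{-2}\psi=g$ for $t\in\R$, $r>r_0$, where $\varkappa$ is bounded. Suppose that $\psi$ is bounded for bounded $r$, that $\sup_t\|\partial\psi(t)\|_{L^2(r,r+1)}\to0$ as $r\to\infty$, and that $|g|\le C_0r^{-3/2-b}$ with $b>0$. Then
\[
\lambda\|P_\lambda\psi(\cdot,r)\|_{L^\infty_t}+\|\partial_rP_\lambda\psi(\cdot,r)\|_{L^\infty_t}\les C_0\,e^{C/(\lambda r)}r^{-1/2-b}.
\]
\end{lemma}
\begin{proof}
Let $y(r)=\sum_\pm\|\partial_\pm P_\lambda\psi(\cdot,r)\|_{L^\infty_t}$. By Bernstein's inequality, $y$ dominates the left side. The hypothesis and the equation show that $\partial P_\lambda\psi(t)$ tends to zero in $H^1(r,r+1)$, uniformly in $t$. Hence $y(r)\to0$. Integrating along characteristics from infinity gives
\[
y(r)\les\int_r^\infty\Big(\frac{y(s)}{\lambda s^2}+C_0s^{-3/2-b}\Big)ds,
\]
and Gronwall's inequality concludes the proof.
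\end{proof}

\section{Proof of the main statement}
In this section we prove Theorem \ref{main}(i), using Theorem \ref{rigid} and the elementary lemmas of the appendices. Fix a finite energy solution $u$. By H\"older's inequality, $\|u(t)/\jx\|_{L^2}\les1$.

\subsection{Energy far from the origin}
\begin{lemma}\label{far}
There are $c_0\in(0,1/2)$ and $E_\infty\geq0$ such that, for all $R\geq1$,
\[
\limsup_{t\to\infty}\Big(\Big|\int_{|x|>R}e(u)\,dx-E_\infty\Big|+\int_{R<|x|<c_0t}e(u)\,dx\Big)\les R^{-2\alpha}.
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{mor} with $j=4$, $\iota=1$ and $G=-Vu$. Then $|M|\les1$ for every admissible $\varrho$, and the terms with $G$ are $O(\varrho^{-2})$. By Young's inequality,
\[
\jx^{-3}u^2\le\eta\jx^{-1}F(u)+C_\eta\jx^{-3-2\alpha}.
\]
Since $\int\sigma\jx^{-3-2\alpha}dx\les\varrho^{-1-2\alpha}$, we obtain
\begin{equation}\label{bulk}
M'\geq c\,\mathcal B(t,\varrho)-C\varrho^{-1-2\alpha},\qquad\mathcal B(t,\varrho)=\frac1\varrho\int_{\varrho/4<|x|<\varrho/2}e(u)\,dx .
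\end{equation}

For $R\geq2$, let $\varrho_s(t)=R+c_4|t-s|$. Given times $s_1,\dots,s_n$ with $s_{i+1}\geq3s_i$, use \eqref{bulk} with $\varrho=\min_i\varrho_{s_i}$. This function equals $\varrho_{s_i}$ on $[s_i,2s_i]$, so
\[
\sum_{i=1}^n\int_{s_i}^{2s_i}\mathcal B(t,\varrho_{s_i}(t))\,dt\les1+nR^{-2\alpha}.
\]
Dividing by $n$, we conclude that
\begin{equation}\label{count}
\limsup_{s\to\infty}\int_s^{2s}\mathcal B(t,\varrho_s(t))\,dt\les R^{-2\alpha}.
\end{equation}

Let $J(t,\varrho)=\int(1-\chi(x/\varrho))(e(u)+\frac12Vu^2)\,dx$. The potential contributes $O(1/\varrho)$ to $J$. Local conservation of energy gives
\[
\Big|\frac d{dt}J(t,\varrho(t))\Big|\les\mathcal B(t,\varrho(t))+\varrho^{-2}.
\]
By \eqref{bulk} with $\varrho=c_4t/2$, the function $J(t,c_4t/2)$ has a limit $E_\infty$. For large $s$, the graph of $\varrho_s$ meets the line $\varrho=c_4t/2$ at a time in $[s,2s]$. Thus \eqref{count} implies
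\[
\limsup_{s\to\infty}|J(s,R)-E_\infty|\les R^{-2\alpha}.
\]
Comparing $J(t,2R)$, $J(t,4R)$ and $J(t,c_4t/2)$ proves the lemma with $c_0=c_4/8$.
\end{proof}

\subsection{Limit solutions}
Let $t_n\to\infty$. By the Rellich and Arzel\`a--Ascoli theorems, along a subsequence $u(t_n+\cdot)\to U$ in $C_{loc}(\R;L^{2p}_{loc})$, and $\partial u(t_n+t)\rightharpoonup\partial U(t)$ for every $t$. The function $U$ solves \eqref{eq} on $\R\times\R^2$ and is bounded in $\X\times L^2$. Lemma \ref{far} and H\"older's inequality give
\begin{equation}\label{KO}
E_R(U)+L_R(U)\les R^{-\alpha}.
\end{equation}
For $\tau\in\R$, the difference $w=U(\cdot+\tau)-U$ satisfies
\begin{equation}\label{diff}
\Box w+qw=0,\qquad q=V+\int_0^1f'(U+sw)\,ds .
\end{equation}

\begin{lemma}\label{reg}
We have $E_R(w)+L_R(w)\les|\tau|R^{-1-\alpha}$. Moreover,
\[
\sup_t\|\partial^2U(t)\|_{L^2(\A_R)}\les R^{-1-\alpha},\qquad|U|\les\jx^{-\alpha}.
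\]
\end{lemma}
\begin{proof}
By \eqref{KO}, $L_R(w)\les|\tau|R^{-1-\alpha}$. The rescaled Sobolev inequality on $\A_R$ gives $\|q(t)\|_{L^4(\A_R)}\les R^{-3/2}$ and, for every $\eta>0$,
\[
\|w(t)\|_{L^4(\A_R)}\le R^{1/2}\big(\eta E_R(w)+C_\eta L_R(w)\big).
\]
Hence $Y_R(qw)\les\eta E_R(w)+C_\eta L_R(w)$. Use Lemma \ref{weighted} with $b_0=\alpha$ and $b=1+\alpha$, take $\eta$ small, and let $K\to\infty$. This proves the first claim.

Letting $\tau\to0$ gives the bound for $\partial U_t$. Then $\Delta U=U_{tt}+VU+f(U)$ has norm $O(R^{-1-\alpha})$ in $L^2(\A_R)$. Interior elliptic estimates and Sobolev embedding give the rest.
\end{proof}

\subsection{The calibrated energy}
Let $Z$ and $P$ be the functions constructed in Lemma \ref{Z}. They satisfy
\begin{equation}\label{HJ}
P'(m)=f(m)-\alpha Z(m)-Z'(m)(Z(m)-\alpha m),
\end{equation}
and $P$ vanishes exactly on $[-m_*,m_*]$. Where $|r^\alpha Q|\le m_*$, solutions of the first order equation $rQ_r=-r^{-\alpha}Z(r^\alpha Q)$ therefore solve $\Delta Q=f(Q)$. We measure the distance from $U$ to this family.

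Fix $z=9/10$ and $\mu=21/10$. Put $v=r^\alpha U$, $m=\bar v$, and
\begin{gather*}
A=\sqrt r\,U_t,\qquad B=\sqrt r\,U_r+r^{-1/2-\alpha}\big(Z(m)+z\tilde v\big),\\
\Pi(v)=\frac12\Big(\ov{v_\theta^2}-z^2\ov{\tilde v^2}\Big)+\Big(\ov{F(v)}-F(m)\Big)+P(m),\\
\pi=r^{-1-2\alpha}\Pi(v),\qquad e_*=\frac12\ov{A^2+B^2}+\pi .
\end{gather*}
The three terms of $\Pi$ are nonnegative, by the inequalities of Wirtinger and Jensen. By \eqref{KO} and Lemma \ref{reg}, $\int_R^{2R}e_*\,dr\les R^{-2\alpha}$. The next lemma improves this scale-invariant bound by a power, since $2\alpha\le1$.

\begin{lemma}\label{calib}
For $R\geq2$ we have $\displaystyle\sup_t\int_R^{2R}e_*(t,r)\,dr\les R^{-11/10}$.
\end{lemma}
\begin{proof}
On $L^2(S^1)$, define the symmetric operator
\[
\K\phi=\Big(\frac12-Z'(m)\Big)\bar\phi+\Big(\frac12-z\Big)\tilde\phi .
\]
Since $0\le Z'\le\nu$, its norm is at most $\kappa=\max(\frac12,\nu-\frac12)$. Direct differentiation gives
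\[
B_r+r^{-1}\K B=\sqrt r\Big(U_{rr}+\frac{U_r}r\Big)-r^{-3/2-\alpha}\big(\alpha Z+Z'(Z-\alpha m)+z^2\tilde v\big).
\]
By \eqref{HJ} and \eqref{eq}, it follows that
\[
B_t=A_r-r^{-1}\K A,\qquad A_t=B_r+r^{-1}\K B-r^{-3/2-\alpha}\Pi'(v)-\sqrt r\,VU .
\]
Here $\Pi'(v)=-v_{\theta\theta}-z^2\tilde v+f(v)-f(m)+P'(m)$ is the gradient of $\Pi$ for the inner product $\ov{\phi_1\phi_2}$.

We have $A=r^{1/2-\alpha}v_t$ and $B=r^{-1/2-\alpha}(rv_r+Z(m)+z\tilde v-\alpha v)$. We therefore obtain two balance laws:
\begin{align*}
\partial_te_*&=\partial_r\ov{AB}-\sqrt r\,\ov{VUA},\\
\partial_t\ov{AB}&=\partial_r(e_*-2\pi)-r^{-1}\ov{(A-B)\K(A+B)}-r^{-2-2\alpha}\Pi^\sharp-\sqrt r\,\ov{VUB},
\end{align*}
where
\begin{equation}\label{sharp}
\Pi^\sharp=(1+2\alpha)\Pi(v)+\ov{\Pi'(v)\,(Z(m)+z\tilde v-\alpha v)} .
\end{equation}
Lemma \ref{convex} states that $\Pi^\sharp\geq\mu\Pi$.

Take the functions $a,h$ and the exponents $\gamma<2\alpha$, $n=\mu-\gamma>1$ from Lemma \ref{mult}. For $t\geq2$, let
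\[
\mathcal M(t)=\int_0^\infty(1-\chi(r/4))\big(ae_*-h\ov{AB}\big)\,dr .
\]
Since $a+h\les\min(r^\gamma,r^\mu t^{-n})$ and $\gamma<2\alpha<\mu$, the integral converges and $|\mathcal M(t)|\les t^{\gamma-2\alpha}\to0$.

Differentiate in $t$. The terms where a derivative falls on the cutoff are $O(t^{-n})$. So are the terms with $V$, which are bounded by $t^{-n}\sum_RR^{\mu-2-2\alpha}$. What remains is the integral of $1-\chi(r/4)$ times
\begin{multline*}
\frac14\partial_+(a+h)\,\ov{(A-B)^2}+\frac14\partial_-(a-h)\,\ov{(A+B)^2}+\frac hr\ov{(A-B)\K(A+B)}\\
+(a_t-h_r)\pi+\frac hr\,r^{-1-2\alpha}\Pi^\sharp .
\end{multline*}
The first line is nonnegative by \eqref{c1}. The second is nonnegative by \eqref{c2} and $\Pi^\sharp\geq\mu\Pi$. Thus $\mathcal M'\geq-Ct^{-n}$, and integration from $R$ to $\infty$ gives $\mathcal M(R)\le CR^{1-n}$.

The constants are unchanged if $U$ is translated or reflected in time. Apply the last inequality to $U(t_0+(t-R))$ and to $U(t_0-(t-R))$, and add. The terms with $\ov{AB}$ cancel, leaving
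\[
\int_2^\infty a(R,r)\,e_*(t_0,r)\,dr\les R^{1-n}.
\]
Since $a\geq0$ and $a(R,r)\sim R^\gamma$ for $R\le r\le2R$, the lemma follows from $1-n-\gamma=1-\mu$.
\end{proof}

\subsection{The tail is stationary}
Lemma \ref{calib} implies that $E_R(\tilde U)+L_R(\tilde U)\les R^{-11/20}$ and, uniformly in $t$,
\begin{equation}\label{small}
\int_R^{2R}\Big(|rm_t|^2+|rm_r-\alpha m+Z(m)|^2+P(m)\Big)\frac{dr}r\les R^{-1/10}.
\end{equation}
By Lemma \ref{reg}, the rescalings $R^\alpha U(t_0+Rt,Rx)$ are bounded in $L^\infty_tH^2$ on annuli, and are equicontinuous there. Using the inequality $\|\phi\|_{L^\infty}^2\les\|\phi\|_{L^2}\|\phi\|_{H^2}$ for $\tilde U$, and the bound on $P(m)$, we get
\begin{equation}\label{pt}
|\tilde U|\les\jx^{-\alpha-1/40},\qquad\limsup_{r\to\infty}\ \sup_t|m(t,r)|\le m_* .
\end{equation}

\begin{lemma}\label{tail}
The function $r^\alpha\bar U(0,r)$ has a limit as $r\to\infty$, and
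\[
|U(t,x)-\bar U(0,|x|)|\les\jx^{-\alpha-1/40}\quad\text{for all }t,x .
\]
\end{lemma}
\begin{proof}
\emph{The limit.} Let $s=\log r$ and $t=0$. By \eqref{small}, $m_s=\alpha m-Z(m)+\epsilon(s)$, with $\epsilon$ integrable at infinity. Multiply by $\alpha m-Z(m)$ and integrate. As $m$ is bounded, this shows that $\alpha m-Z(m)$ is square integrable at infinity. It is uniformly continuous, so it tends to zero. The only zeros of $\alpha m-Z(m)$ are $0$ and $\pm m_*$, so $m$ converges.

\emph{The nonradial part.} We claim that
\begin{equation}\label{nonrad}
E_R(\tilde U)+L_R(\tilde U)\les R^{-9/10}.
\end{equation}
The function $-\Box\tilde U$ is the nonradial part of $f(U)-f(\bar U)+VU$. Hence $Y_R(\Box\tilde U)\les L_R(\tilde U)+R^{-1-\alpha}$. Lemma \ref{weighted}, with $b_0=\alpha$ and $b=9/10$, gives
\[
\|E(\tilde U)\|_K\les N_K+1,\qquad N_K=\|L(\tilde U)\|_K .
\]
It suffices to show that $N_K$ is bounded. If it is not, choose $t_K$ and $R_K$ at which the supremum is attained within a factor of $2$. Necessarily $R_K\to\infty$. Put
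\[
\Phi_K(t,x)=N_K^{-1}\omega_K(R_K)\,\tilde U(t_K+R_Kt,R_Kx).
\]
On $|x|\sim\rho$, the $L^2$ norms of $\partial\Phi_K$ and $\Phi_K/\rho$ are $O(\rho^{-\alpha}+\rho^{-9/10})$. A subsequence therefore converges in $C_{loc}L^2_{loc}$, on $\R\times(\R^2\setminus0)$, to some $\Phi\neq0$ with $\bar\Phi=0$ and the same bounds.

By equicontinuity and \eqref{small}, we may assume that $m(t_K+R_Kt,R_Kr)$ converges locally uniformly to a bounded function $m_\infty(r)$, independent of $t$. By \eqref{pt},
\[
\Box\Phi+r^{-2}f'(m_\infty(r))\Phi=0 .
\]
Let $\Phi_\ell$, $\ell\neq0$, be a Fourier coefficient of $\Phi$ in $\theta$. Lemma \ref{oned} with $g=0$ applies to $\sqrt r\,\Phi_\ell$ and gives $P_\lambda\Phi_\ell=0$ for all $\lambda$. Being bounded in $t$, the function $\Phi_\ell$ is independent of $t$. Thus
\[
\partial_s^2\Phi_\ell=(\ell^2+f'(m_\infty))\Phi_\ell,\qquad\ell^2+f'(m_\infty)\geq1,\qquad|\Phi_\ell|\les e^{9|s|/10}.
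\]
Comparison with $\eta\cosh s$, for arbitrary $\eta>0$, gives $\Phi_\ell=0$. This contradiction proves \eqref{nonrad}.

\emph{The radial part.} By Taylor's formula, \eqref{nonrad} and the trace inequality,
\[
|\Box\bar U+f(\bar U)|\les r^{-2+\alpha}\,\ov{\tilde U^2}+r^{-3-\alpha}\les r^{-13/4}\qquad(r\geq1).
\]
For $\tau\in\R$, let $\psi=\sqrt r\,(\bar U(t+\tau,r)-\bar U(t,r))$. Then
\[
\psi_{rr}-\psi_{tt}=\Gamma,\qquad\Gamma=r^{-2}\varkappa(t,r)\psi+O(r^{-11/4}),
\]
where $\varkappa+\frac14$ is an average of values of $r^2f'$ between $\bar U(t,r)$ and $\bar U(t+\tau,r)$. By \eqref{pt} and $\nu^2\le5/4$, there is $r_0$ such that $|\varkappa|\le9/8$ for $r\geq r_0$. Neither $r_0$ nor the implicit constant depends on $\tau$.

By Lemma \ref{reg} and $\alpha\geq1/4$, the quantity $N=\sup_{t,\,r\geq r_0}r^{3/4}|\psi|$ is finite. Moreover,
\[
\psi(t,r)=\frac12\int_r^\infty\int_{|t'-t|<r'-r}\Gamma(t',r')\,dt'\,dr' .
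\]
Indeed, the difference of the two sides is a free one-dimensional wave that tends to zero uniformly as $r\to\infty$, so it vanishes. Since $\int_r^\infty(r'-r)r'^{-11/4}dr'=\frac{16}{21}r^{-3/4}$, we find
\[
N\le\frac{16}{21}\cdot\frac98N+C=\frac67N+C .
\]
Thus $N$ is bounded independently of $\tau$, and $|\bar U(t,r)-\bar U(0,r)|\les r^{-5/4}$. Together with \eqref{pt}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
By Lemma \ref{tail}, the potential in \eqref{diff} has the form required in Theorem \ref{rigid}, with $q_0=f'(\bar U(0,r))$. By \eqref{KO}, $w$ satisfies the remaining hypotheses, with $W=\int_t^{t+\tau}U\,dt'$. Hence $w=0$ for every $\tau$, which means that $U=Q\in\Sigma$.

We now show that the convergence is strong. The functions $w_n=u(t_n+\cdot)-Q$ and $\Box w_n$ tend to zero in $C_{loc}L^2_{loc}$. By Lemma \ref{far}, $\limsup_n\|\partial w_n(t)\|_{L^2(\A_R)}\les R^{-\alpha}$ for each $t$. Put $J_n(t)=\int\chi(x/4R)|\partial w_n|^2dx$.

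Use \eqref{id} with $\iota=0$, $h=r\chi(x/4R)$ and $k=\frac12\chi(x/4R)$, for which $|M|\les R$. Together with the local energy identity, it gives, for fixed $R$ and $T$,
\begin{gather*}
\limsup_n\int_0^TJ_n\,dt\les R+TR^{-2\alpha},\\
\limsup_n\ \sup_{[0,T]}|J_n(t)-J_n(0)|\les TR^{-1-2\alpha}.
\end{gather*}
The choice $T=R^{1+\alpha}$ yields $\limsup_nJ_n(0)\les R^{-\alpha}$. Letting $R\to\infty$, we see that $\partial w_n(0)\to0$ in $L^2_{loc}$.

Finally, the limit set of a continuous precompact curve in a metric space is compact and connected.
\end{proof}

\section{Proof of the rigidity theorem}\label{s:rigid}
\begin{proof}[Proof of Theorem \ref{rigid}]
\emph{Rapid decay.} Suppose that $E_R(w)+L_R(w)\les R^{-b_0}$ for some $b_0>0$. We show that the same holds with $b=b_0+\epsilon/2$. Let
\[
\nu_\ell=\big(\ell^2+\lim_{r\to\infty}r^2q_0\big)^{1/2},
\]
and choose $b'\in(b,b_0+\epsilon)$ different from every $\nu_\ell$.

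Fix a Fourier coefficient $w_\ell$ in $\theta$. The function $\sqrt r\,w_\ell$ satisfies the hypotheses of Lemma \ref{oned} for $r>1$, with $\varkappa=\ell^2-\frac14+r^2q_0$ and $|g|\les r^{-3/2-b'}$. Write $\phi=P_\lambda w_\ell$, $s=\log r$, and let $\|\cdot\|$ be the norm of $L^\infty_t$. For any fixed $\eta>0$, that lemma gives
\begin{equation}\label{outer}
\lambda r\|\phi\|+\|\phi_s\|\les_\eta r^{-b'}\qquad\text{for }r\geq\max(1,\eta/\lambda).
\end{equation}

Consider next an interval $r_0\le r\le\eta/\lambda$, which we write as $s_0\le s\le s_1$. There
\[
\phi_{ss}-\nu_\ell^2\phi=\Gamma,\qquad\Gamma=r^2\phi_{tt}+(\ell^2+r^2q_0-\nu_\ell^2)\phi+O(r^{-b'}).
\]
Factor the operator as $(\partial_s-\nu_\ell)(\partial_s+\nu_\ell)$. Integrate the first factor from $s_1$. Integrate the second from $s_0$ if $b'<\nu_\ell$, and from $s_1$ if $b'>\nu_\ell$. The result is
\[
\sup e^{b's}\|\phi\|\le C\Big(e^{b's_0}\|\phi(s_0)\|+e^{b's_1}(\|\phi(s_1)\|+\|\phi_s(s_1)\|)+\sup e^{b's}\|\Gamma\|\Big),
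\]
where $C$ depends only on $b'$ and $\nu_\ell$. We have $\|r^2\phi_{tt}\|\les\eta^2\|\phi\|$. Hence the first two terms of $\Gamma$ are absorbed once $\eta$ is small and $r_0$ is large. The boundary terms are bounded independently of $\lambda$, by \eqref{outer} and the trace inequality. Consequently
\[
L_R(P_\lambda w_\ell)\les R^{-b'}\min(1,(\lambda R)^{-1})
\]
for all $\lambda$ and all large $R$.

Since $w=\partial_tW$, we also have $L_R(P_{<\lambda}w)\les\lambda R^C$. Use this bound for the frequencies below $R^{-C-b'}$, and sum the previous one over the other frequencies. We get $L_R(w_\ell)\les R^{-b'}\log(2R)\les R^{-b}$, with a constant depending on $\ell$.

The modes with $|\ell|>\ell_0$ contribute at most $CE_R(w)/\ell_0$ to $L_R(w)$. Moreover, $Y_R(qw)\les L_R(w)$. Lemma \ref{weighted} therefore gives
\[
\|E(w)\|_K\les\|L(w)\|_K\le C(\ell_0)+C\ell_0^{-1}\|E(w)\|_K .
\]
Take $\ell_0$ large and let $K\to\infty$. This proves the bound with exponent $b$. By iteration, $E_R(w)+L_R(w)$ decays faster than any power of $R$.

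\emph{A Carleman estimate.} For $N\in\mathbb N+\frac12$ with $N>1$, and $v\in C_c^\infty(\R\times(\R^2\setminus0))$, we claim that
\begin{equation}\label{carl}
\|r^{N-1}v\|_{L^2_{t,x}}\le\frac3N\|r^{N+1}\Box v\|_{L^2_{t,x}}.
\end{equation}
It suffices to treat one Fourier mode. Put $y=e^{Ns}v_\ell$ and
\[
\mathcal Sy=y_{ss}+(N^2-\ell^2)y-e^{2s}y_{tt}.
\]
In $L^2(dt\,ds)$, the claim reads $\|y\|\le3X/N$, where $X=\|\mathcal Sy-2Ny_s\|$. Integration by parts gives
\begin{gather*}
X^2=\|\mathcal Sy\|^2+4N^2\|y_s\|^2+4N\|e^sy_t\|^2,\\
\langle\mathcal Sy,y\rangle=(N^2-\ell^2)\|y\|^2-\|y_s\|^2+\|e^sy_t\|^2 .
\end{gather*}
Since $|N^2-\ell^2|\geq N/2$, these imply $\frac N2\|y\|^2\le X\|y\|+X^2/(4N)$. This proves \eqref{carl}.

By truncation and mollification, \eqref{carl} applies to $v=\chi(|t|/T)w$. We have $|q|\le C_0r^{-2}$ for some $C_0$. Fix $N>6C_0$, so that the term $qv$ is absorbed by the left side. By the rapid decay of $w$, the commutator with the time cutoff contributes $O(T^{-1/2})$. Letting $T\to\infty$ gives $w=0$.
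\end{proof}

\section{Proof of the decomposition}\label{s:rad}
We use the following fact about radiation fields \cite{Fri,LSW2}. For every finite energy free wave $v$ in the plane, there is a unique $g\in L^2(\R\times S^1)$ such that
\[
\big\|\partial v(t)-r^{-1/2}g(r-t,\theta)\,(-1,x/r)\big\|_{L^2(\R^2)}\to0\quad\text{as }t\to\infty,
\]
and every $g\in L^2(\R\times S^1)$ arises in this way.

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
By finite speed of propagation, $u=0$ for $r>t+R_0$. H\"older's inequality gives
\begin{equation}\label{Vu}
\|Vu(t)\|_{L^2(|x|>\rho)}\les\rho^{-2-2/(p+1)}.
\end{equation}
Hence the energy fluxes
\[
\int_{\{r=t-T\}}\Big(\frac12(\partial_+u)^2+\frac{u_\theta^2}{2r^2}+F(u)\Big)\,r\,d\theta\,dt
\]
are bounded uniformly in $T$.

\emph{The free wave.} Fix $T\geq1$. Averaging the fluxes shows that
\[
\mathcal F(t)=t^{-2}+\int_{|x|>t-T}\big(r^{-2}u_\theta^2+F(u)\big)\,dx
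\]
is bounded and integrable on $[2T,\infty)$. On the shell $t-T<r<t+R_0$, use the coordinates $r$ and $y=t\mathcal F^{1/2}\theta$. The shell becomes a cylinder of fixed width and of circumference at least $2\pi$, and $dx\sim\mathcal F^{-1/2}dr\,dy$.

On this cylinder $\|u\|_{H^1}^2\les\mathcal F^{1/2}$, by Poincar\'e's inequality in $r$. The Gagliardo--Nirenberg inequality $\int|u|^{2p}\les\|u\|_{H^1}^{p-1}\int|u|^{p+1}$ then yields
\[
\int_{|x|>t-T}|u|^{2p}dx\les_T\mathcal F^{1+(p-1)/4}\les_T\mathcal F^2 .
\]
Together with \eqref{Vu}, this shows that $\Box u\in L^1_tL^2_x$ on $\{|x|>t-T,\ t>0\}$. In that region $u$ therefore agrees with a function that converges to a free wave in the energy norm.

The radiation fields obtained for different $T$ agree on the overlaps of the half-lines $(-T,\infty)$. Their norms on these half-lines are bounded uniformly in $T$. They thus define a single free wave $u_L$ such that
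\begin{equation}\label{ext}
\|\partial(u-u_L)(t)\|_{L^2(|x|>t-T)}\to0\quad\text{for every }T .
\end{equation}

\emph{No energy is left behind the front.} Put $\psi=\sqrt r\,u$ and $\pi_0=\frac{u_\theta^2}{2r}+rF(u)-\frac{u^2}{8r}$, and define
\begin{align*}
\mathcal Z&=\frac{t+r}4(\partial_+\psi)^2+\frac{t-r}4(\partial_-\psi)^2+t\pi_0,\\
\mathcal J&=\frac{t+r}4(\partial_+\psi)^2-\frac{t-r}4(\partial_-\psi)^2-r\pi_0 .
\end{align*}
Multiplying the equation for $\psi$ by $t\psi_t+r\psi_r$ gives
\begin{equation}\label{scal}
\partial_t\bar{\mathcal Z}-\partial_r\bar{\mathcal J}=-\frac{p-5}2\,r\,\ov{F(u)}-\ov{V\psi(t\psi_t+r\psi_r)} .
\end{equation}

First integrate \eqref{scal} in $r$ against $1-\chi(r/(2c_0t))$. By Lemma \ref{far}, the terms with derivatives of the cutoff are $o(1)$ as $t\to\infty$. So is the term with $V$, by \eqref{Vu}. The integral of $\bar{\mathcal Z}$ against the cutoff is therefore at most $o(t)$.

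The negative terms in $\mathcal Z$ come from $tu^2/r$ and from the strip $t<r<t+R_0$. They contribute $o(t)$ and $O(1)$, respectively. Hence
\begin{equation}\label{ot}
\int_{c_0t}^\infty\ov{|\mathcal Z|}\,dr=o(t),\qquad\int_{c_0t<|x|<t/2}e(u)\,dx=o(1).
\end{equation}
By Lemma \ref{far}, it follows that $\int_{|x|>t/2}e(u)\,dx\to E_\infty$.

Next integrate \eqref{scal} over the region $r>t-T$, $2T<t<t_1$. The term with $V$ is $O(1)$, by \eqref{Vu}. On the final slice, Poincar\'e's inequality gives $\int\bar{\mathcal Z}\,dr\geq-C-CT^2/t_1$. Letting $t_1\to\infty$ and using \eqref{ot} at time $2T$, we obtain
\[
\int_{2T}^\infty\Big(\frac{t+r}2\ov{(\partial_+\psi)^2}+T\bar\pi_0\Big)\Big|_{r=t-T}\,dt\le o(T)\qquad\text{as }T\to\infty .
\]
On this part of the cone, $\int\ov{u^2}\,dr/r\les T^{-4/(p+1)}$, by H\"older's inequality and the flux bound. Dividing by $T$, we see that the energy flux through it is $o(1)$. Therefore
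\[
\liminf_{t\to\infty}\int_{|x|>t-T}e(u)\,dx\geq E_\infty-o(1)\qquad\text{as }T\to\infty .
\]
With Lemma \ref{far}, this gives
\begin{equation}\label{mid}
\lim_{R,T\to\infty}\ \limsup_{t\to\infty}\int_{R<|x|<t-T}e(u)\,dx=0 .
\end{equation}

\emph{Conclusion.} Given $t_n\to\infty$, pass to a subsequence with limit $Q$ as in part (i), and consider $\partial(u-Q-u_L)(t_n)$. It tends to zero in $L^2(|x|<R)$ by (i), and in $L^2(|x|>t_n-T)$ by \eqref{ext}. In the region between them, each of $\partial u$, $\nabla Q$ and $\partial u_L$ is small when $R$ and $T$ are large. For $u$ this is \eqref{mid}, and for $u_L$ it follows from the radiation field. This proves (ii).
\end{proof}

\appendix
\section{The field of radial steady states}
\begin{lemma}\label{Z}
There are an odd Lipschitz function $Z$, with $0\le Z'\le\nu$, and an even $C^1$ function $P\geq0$ that satisfy \eqref{HJ} and have the following properties. Put $\beta=Z(m)/m$.

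\textup{(a)} If $0<m<m_*$, then $P=0$, $0<\beta<\alpha$, and $m^{p-1}\le\beta^3/\alpha$.

\textup{(b)} If $m>m_*$, then $Z=\alpha m_*+\frac34(m-m_*)$, $P>0$, and $(m-m_*)P'\geq2P$.
\end{lemma}
\begin{proof}
For a positive radial solution of $\Delta Q=f(Q)$, the quantities $m=r^\alpha Q$ and $\beta=-rQ_r/Q$ obey, in the variable $s=\log r$,
\[
m_s=(\alpha-\beta)m,\qquad\beta_s=\beta^2-m^{p-1}.
\]
With $X=\beta/\alpha$ and $Y=m^{p-1}/\alpha^2$, this becomes
\[
\alpha^{-1}X_s=X^2-Y,\qquad\alpha^{-1}Y_s=(p-1)(1-X)Y .
\]
The point $(1,1)$ is a saddle, and its stable direction has slope $1+\sqrt p>3$. The stable branch with $X<1$ thus lies in the region $\{0<X<1,\ 0<Y<X^3\}$ for large $s$.

On the curve $Y=X^3$ we have
\[
\alpha^{-1}(Y-X^3)_s=X^3(1-X)(p-1-3X)>0 .
\]
So the branch stays in the region as $s$ decreases. Both $X$ and $Y$ are increasing there, so the branch comes from $(0,0)$. Along it $m$ runs through $(0,m_*)$, and we define $Z(m)=\beta m$. Then
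\[
Z'=\frac{\alpha\beta-m^{p-1}}{\alpha-\beta}>0 .
\]
This is \eqref{HJ} with $P=0$, and (a) holds.

Differentiating \eqref{HJ}, we find that $\xi=Z'(m(s))$ satisfies $\xi_s=\xi^2-f'(m)\geq\xi^2-\nu^2$. If $\xi$ ever exceeded $\nu$, it would blow up at a finite value of $s$. Hence $Z'\le\nu$.

For $m\geq m_*$, define $Z$ as in (b), and recall that $\nu\geq3/4$. Then \eqref{HJ} reads
\[
P'=m^p-m_*^p-\tfrac9{16}(m-m_*).
\]
This function is strictly convex, vanishes at $m_*$, and has slope $\nu^2-\frac9{16}\geq0$ there. With $P(m_*)=0$, the claims in (b) follow.
\end{proof}

\section{A convexity inequality}
\begin{lemma}\label{convex}
For all $v\in H^1(S^1)$, the quantity \eqref{sharp} satisfies $\Pi^\sharp\geq\mu\Pi$.
\end{lemma}
\begin{proof}
By symmetry and continuity we may assume that $m>0$. Write $\Pi=\Pi_1+\Pi_2+P(m)$, with $\Pi_1=\frac12(\ov{v_\theta^2}-z^2\ov{\tilde v^2})$ and $\Pi_2=\ov{F(v)}-F(m)$. Put $I=\ov{\tilde vf(v)}$. By homogeneity,
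\[
m\big(\ov{f(v)}-f(m)\big)=(p+1)\Pi_2-I .
\]
Using $\alpha(p+1)=2+2\alpha$, we obtain
\[
\Pi^\sharp-\mu\Pi=(1+2z-\mu)\Pi_1+(a_1I-a_2\Pi_2)+\big[(1+2\alpha-\mu)P+(Z-\alpha m)P'\big],
\]
where
\[
a_1=z-\beta=0.9-\beta>0,\qquad a_2=1+\mu-(p+1)\beta=3.1-(p+1)\beta .
\]
By Lemma \ref{Z}, the bracket is at least $(\frac52-\mu)P\geq0$. The first term is at least $0.7\cdot0.095\,\ov{\tilde v^2}=0.0665\,\ov{\tilde v^2}$. For the middle term, Taylor's formula gives
\[
a_1I-a_2\Pi_2=\ov{\tilde v^2\int_0^1(a_1-a_2+a_2s)\varphi(s)\,ds},\qquad\varphi(s)=f'(m+s\tilde v).
\]
If $a_2\le a_1$, this is nonnegative. That includes the case $m\geq m_*$, for then $p\beta\geq2+\alpha>2.2$. So assume that $m<m_*$ and $a_2>a_1$. We also have $a_2\le4a_1$, and by Lemma \ref{Z}(a),
\[
\varphi(0)\le\tfrac12p(p-1)\beta^3 .
\]

We use the two inequalities
\begin{equation}\label{two}
\int_0^1(3s-2)\varphi\,ds\geq-\frac12\varphi(0),\qquad\int_0^1(4s-3)\varphi\,ds\geq-\frac32\varphi(0).
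\end{equation}
For the first, replace the convex function $\varphi$ by its secant through $s=0$ and $s=2/3$. This lowers the integral, and the secant gives equality.

For the second, note that $(\varphi/\varphi(0))^{1/4}$ is convex because $p\geq5$. Let $1+\lambda s$ be its secant through $s=0$ and $s=3/4$. If $\lambda\le0$, then $\varphi\le\varphi(0)$ on $[0,3/4]$, and the integral is at least $-\frac98\varphi(0)$. If $\lambda>0$, it is at least $\varphi(0)$ times
\[
\int_0^1(4s-3)(1+\lambda s)^4ds=-1-\frac23\lambda+\frac15\lambda^3+\frac1{15}\lambda^4\geq-\frac32 .
\]

Suppose first that $a_2\le3a_1$. Then
\[
a_1-a_2+a_2s=\tfrac12(3a_1-a_2)s+\tfrac12(a_2-a_1)(3s-2).
\]
By \eqref{two}, the integral in $s$ is at least $-\frac14(a_2-a_1)\varphi(0)$. Maximizing over $\beta$,
\[
\frac14(a_2-a_1)\varphi(0)\le\frac{p(p-1)}8(2.2-p\beta)\beta^3\le\frac{27\cdot2.2^4}{256}\cdot\frac{p-1}{8p^2}<0.05 .
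\]
Suppose next that $3a_1<a_2\le4a_1$, which forces $\beta<0.4/(p-2)$. Now
\[
a_1-a_2+a_2s=(4a_1-a_2)(3s-2)+(a_2-3a_1)(4s-3).
\]
The integral is at least $-(a_2-\frac52a_1)\varphi(0)$, and
\[
\Big(a_2-\frac52a_1\Big)\varphi(0)\le0.85\cdot0.032\,\frac{p(p-1)}{(p-2)^3}<0.03 .
\]
In both cases the loss is smaller than $0.0665\,\ov{\tilde v^2}$.
\end{proof}

\section{The multiplier}
\begin{lemma}\label{mult}
Let $\kappa=\max(\frac12,\nu-\frac12)$ and $\mu=2.1$. Put $\gamma=0.49$ if $6\le p\le9$ and $\gamma=0.79$ if $5\le p<6$, so that $\gamma<2\alpha$, and let $n=\mu-\gamma$. There are locally Lipschitz functions $a,h\geq0$ on $\{t,r>0\}$ such that $a+h\les\min(r^\gamma,r^\mu t^{-n})$, $a=\frac9{16}tr^{\gamma-1}$ for $r\geq t$, and almost everywhere
\begin{gather}
\partial_+(a+h)\geq0,\qquad\partial_-(a-h)\geq0,\qquad\partial_+(a+h)\,\partial_-(a-h)\geq4\kappa^2\frac{h^2}{r^2},\label{c1}\\
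a_t-h_r+\mu\frac hr\geq0 .\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
We have $\kappa^2=0.25$ in the first range of $p$ and $\kappa^2\le0.385$ in the second.

For $r\geq t$, set $h=r^\gamma$ and $a=btr^{\gamma-1}$, with $b=9/16$. The two derivatives in \eqref{c1} are
\[
r^{\gamma-1}\big(\gamma+b\mp b(1-\gamma)t/r\big)>0 .
\]
Their product is at least $\big((\gamma+b)^2-b^2(1-\gamma)^2\big)h^2/r^2$. The constant exceeds $1.02$ in the first range and $1.8$ in the second, so \eqref{c1} holds. The left side of \eqref{c2} is $(b+n)r^{\gamma-1}>0$.

For $r\le t$, put $\xi=2r/(t+r)\in(0,1]$, and define $a$ and $h$ by
\[
a+h=\phi=\frac{25}{16}r^\gamma\xi^n,\qquad h-a=g(\xi)\phi,\qquad g(\xi)=0.13+0.15\xi^2 .
\]
Since $g(1)=7/25$, the two definitions agree at $r=t$. From $\partial_+\xi=\xi(1-\xi)/r$ and $\partial_-\xi=-\xi/r$, we compute
\begin{gather*}
\partial_+(a+h)=(\mu-n\xi)\frac\phi r,\qquad\partial_-(a-h)=(\mu g+\xi g')\frac\phi r,\\
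2\Big(a_t-h_r+\mu\frac hr\Big)=\xi\big(ng-(1-\xi)g'\big)\frac\phi r .
\end{gather*}
Inequality \eqref{c2} holds because $ng\geq0.17$ and $(1-\xi)g'\le0.075$. Both derivatives in \eqref{c1} are positive. As $2h=(1+g)\phi$, it remains to check on $[0,1]$ that
\[
d(\xi)=(2.1-n\xi)(0.273+0.615\xi^2)-\kappa^2(1.13+0.15\xi^2)^2\geq0 .
\]
Use $(1.13+0.15\xi^2)^2\le1.2769+0.3615\xi^2$. In the first range $n=1.61$, and
\[
d\geq0.25-0.44\xi+1.2\xi^2-\xi^3=(1-\xi)(0.25-0.19\xi+\xi^2)+0.01\xi^2 .
\]
In the second range $n=1.31$, and
\[
d\geq0.08-0.36\xi+1.15\xi^2-0.81\xi^3=(1-\xi)(0.08-0.28\xi+0.81\xi^2)+0.06\xi^2 .
\]
Both quadratic factors have negative discriminant, so $d\geq0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} S. Alexakis, V. Schlue, A. Shao, \emph{Unique continuation from infinity for linear waves}, Adv. Math. 286 (2016).
\bibitem{AS} S. Alexakis, A. Shao, \emph{Global uniqueness theorems for linear and nonlinear waves}, J. Funct. Anal. 269 (2015).
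\bibitem{BS} H. Bahouri, J. Shatah, \emph{Decay estimates for the critical semilinear wave equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998).
\bibitem{Bec} M. Beceanu, \emph{Decay estimates for the wave equation in two dimensions}, J. Differential Equations 260 (2016).
\bibitem{BO} H. Brezis, L. Oswald, \emph{Remarks on sublinear elliptic equations}, Nonlinear Anal. 10 (1986).
\bibitem{CHS} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
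\bibitem{Fri} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980).
\bibitem{FH} R. Froese, I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).
\bibitem{GP} R. Glassey, H. Pecher, \emph{Time decay for nonlinear wave equations in two space dimensions}, Manuscripta Math. 38 (1982).
\bibitem{JLSX} H. Jia, B. Liu, W. Schlag, G. Xu, \emph{Global center stable manifold for the defocusing energy critical wave equation with potential}, arXiv:1706.09284.
\bibitem{JLX} H. Jia, B. Liu, G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. 339 (2015).
\bibitem{Kom} A. Komech, \emph{Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.
\bibitem{LSW1} L. Li, R. Shen, L. Wei, \emph{Energy distribution of solutions to defocusing semi-linear wave equation in two dimensional space}, Math. Ann. (2023).
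\bibitem{LSW2} L. Li, R. Shen, L. Wei, \emph{Explicit formula of radiation fields of free waves with applications on channel of energy}, Anal. PDE 17 (2024).
\bibitem{MSW} G. Mavrogiannis, A. Soffer, X. Wu, \emph{Decomposition of global solutions for a class of nonlinear wave equations}, arXiv:2409.05272.
\bibitem{MST} J. Metcalfe, J. Sterbenz, D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).
\bibitem{Mor} C. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968).
\bibitem{Nak} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).
\bibitem{WY} D. Wei, S. Yang, \emph{On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$}, Anal. PDE 15 (2022).
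\end{thebibliography}
\end{document}
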